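\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\nbhd}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Orbital stability of Crapper waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Crapper waves are explicit periodic traveling solutions of the Euler equations on deep water with surface tension and no gravity. The family starts at the flat state, overturns, and ends with a profile that touches itself. Numerical studies of their stability to disturbances of the same period have reached conflicting conclusions. We prove that each of these waves is, up to translation, the unique minimizer of the energy at its momentum, and that each is orbitally stable in the energy space. The stability estimate is Lipschitz, is uniform over the family, and assumes no bound on higher norms of the solution. The same holds along the whole branch of capillary-gravity waves when gravity is weak and the depth is large.

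Following Mielke and Chen--Walsh, we minimize over the velocity to obtain an augmented potential that depends on the surface alone. In terms of the square root of the derivative of the conformal map, this potential is governed by an inequality of Carleman, whose extremal functions turn out to be the Crapper waves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec intro}

We study periodic waves on the surface of a two-dimensional ideal fluid when surface tension is the dominant restoring force. This is the regime of short ripples, and it contains one of the few explicit solutions of the water wave problem, the family found by Crapper \cite{crapper} in 1957. These are the standard example of steady waves that overhang, and several constructions of large waves start from them. Their dynamics are much less well understood. In this paper we prove that every Crapper wave is nonlinearly stable under perturbations of the same period, and that this survives the addition of weak gravity and a deep bed.

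Choose units in which the density and the coefficient of surface tension are $1$ and the period is $2\pi$. Two parameters remain, the gravity $g\ge0$ and the mean depth $d\in(0,\infty]$. The free surface $\Gamma$ is a $C^2$ Jordan curve that winds once around the cylinder $(\R/2\pi\Z)\times\R$, from left to right, and lies above the bed $\{y=-d\}$. It need not be a graph. We fix its mean level by $\int_\Gamma y\dd x=0$, and write $\Omega$ for the region between $\Gamma$ and the bed. The velocity is $\nabla\phi\in L^2(\Omega)$, where $\phi$ is single valued and
\begin{subequations}\label{euler}
\begin{equation}\label{laplace}
\Delta\phi=0\quad\text{in }\Omega,\qquad \partial_y\phi=0\quad\text{on }\{y=-d\}\text{ if }d<\infty .
\end{equation}
We call such a pair $(\Gamma,\phi)$ a \emph{configuration}. A classical solution of the water wave problem is a smooth family of smooth configurations for which
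\begin{equation}\label{boundary}
\Gamma\text{ moves with normal velocity }\partial_n\phi,\qquad
\partial_t\phi+\tfrac12|\nabla\phi|^2+gy=\kappa+\text{const}\quad\text{on }\Gamma .
\end{equation}
\end{subequations}
Here $n$ points out of the fluid, the constant may depend on time, and the curvature $\kappa$ equals $\eta''/(1+\eta'^2)^{3/2}$ on a graph $y=\eta(x)$. Classical solutions conserve the energy and momentum \cite{benjaminolver}, which we normalize as
\begin{equation}\label{EP}
E:=\frac1\pi\left(\frac12\int_\Omega|\nabla\phi|^2\dd x\dd y+|\Gamma|-2\pi+\frac g2\int_\Gamma y^2\dd x\right),\qquad
P:=\frac1\pi\int_\Omega\partial_x\phi\dd x\dd y .
\end{equation}

To compare surfaces that overhang, let $Z=Z(w)$ be the conformal map of a periodic horizontal strip or half-plane onto $\Omega$, with $Z(\alpha)$, $\alpha\in\R$, parameterizing $\Gamma$. Its normalization is given in Section~\ref{sec conformal}. Put $\psi(\alpha):=\phi(Z(\alpha))$. The distance from a configuration to the translates of a second one, marked by a star, is
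\begin{equation}\label{distance}
\dist:=\inf_{s\in\R}\Big(\big\|\sqrt{Z_\alpha}-\sqrt{Z^*_\alpha}(\cdot-s)\big\|_{L^2}+\big\|\psi-\psi^*(\cdot-s)\big\|_{\dot H^{1/2}}\Big),
\end{equation}
with norms taken over one period. This is the energy norm: when $g=0$ and $d=\infty$, one has $\pi E=\|\sqrt{Z_\alpha}-1\|_{L^2}^2+\frac12\|\psi\|_{\dot H^{1/2}}^2$.

\subsection{Statement of results}

For $g=0$ and $d=\infty$, the Crapper wave with parameter $A\in[0,1)$ has conformal map and speed
\begin{equation}\label{crapper}
Z^A(w):=w+\frac{4iAe^{-iw}}{1-Ae^{-iw}}-\frac{8iA^2}{(1-A^2)^2},\qquad c_A:=\sqrt{\frac{1-A^2}{1+A^2}},
\end{equation}
and its potential is given by $\phi\circ Z^A=c_A\re(Z^A-w)$. The profile overhangs for $A>\sqrt2-1$. It is embedded for $A<A_*\approx0.4547$, and at $A_*$ it encloses a bubble. The momentum and energy are
\begin{equation}\label{PAeA}
P_A:=\frac{16A^2}{(1-A^2)^{3/2}(1+A^2)^{1/2}},\qquad e_A:=\frac{8A^2(2+A^2)}{1-A^4}.
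\end{equation}
The quotient $P_A/A^2$ increases from $16$ to $\infty$. Kinnersley \cite{kinnersley} found analogues in finite depth. Nearby waves with small gravity were constructed by Akers, Ambrose, and Wright \cite{aaw}, de Boeck \cite{deboeck}, and C\'ordoba, Enciso, and Grubic \cite{ceg}. Nondegeneracy and uniqueness for the steady problem are treated in \cite{okamotoshoji,okamoto}.

Away from small amplitude, the stability of these waves has been studied by computation. Hogan \cite{hogan} reported instability to superharmonic disturbances, meaning those with the period of the wave, at intermediate amplitudes. Tiron and Choi \cite{tironchoi} later found no superharmonic instability at any amplitude, while confirming instability to disturbances of longer period. Blyth and P\u{a}r\u{a}u \cite{blythparau} found that Kinnersley's waves are superharmonically unstable on a sheet with two free surfaces. For recent computations with weak surface tension, see \cite{sheltonrook}. The rigorous spectral theory of periodic capillary-gravity waves \cite{huryang,sunwahlen,hsiaomaspero,hsiaowang} concerns small amplitude.

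Our first result is a sharp inequality between the two conserved quantities.

\begin{theorem}[Energy minimizers]\label{thm min}
Let $g=0$ and $d=\infty$. Given any configuration, define $A\in[0,1)$ by $|P|=P_A$. Then $E\ge e_A$. Equality holds if and only if, after a translation and possibly a change of sign of $\phi$, the configuration is the Crapper wave with parameter $A$.
\end{theorem}

A quantitative form of this inequality gives the main theorem.

\begin{theorem}[Crapper waves]\label{thm crapper}
Let $g=0$ and $d=\infty$. There are absolute constants $\delta_0,C>0$ with the following property. Let $0\le A<A_*$, let a classical solution of \eqref{euler} be given on $[0,t_0)$ with $t_0\le\infty$, and let $\dist(t)$ be its distance \eqref{distance} from the Crapper wave with parameter $A$. If $\dist(0)\le\delta_0$, then
\begin{equation}\label{stability}
\sup_{0\le t<t_0}\dist(t)\le C\dist(0).
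\end{equation}
\end{theorem}

\begin{remark}
No bound on any higher norm is assumed, and the constants do not degenerate at the flat state or at the touching wave. The proof uses only that $P(t)=P(0)$ and $E(t)\le E(0)$. We do not claim that $t_0=\infty$. Since $\|Z_\alpha-Z_\alpha^*\|_{L^1}\le\|\sqrt{Z_\alpha}-\sqrt{Z^*_\alpha}\|_{L^2}\|\sqrt{Z_\alpha}+\sqrt{Z^*_\alpha}\|_{L^2}$, the estimate keeps the surface uniformly close to a translate of the wave. In particular, a small perturbation of an overhanging Crapper wave overhangs for as long as it exists. We know of no earlier nonlinear stability theorem for a water wave that is known to overhang.
\end{remark}

Theorem~\ref{thm crapper} is the case $g=0$, $d=\infty$ of the next statement.

\begin{theorem}[Gravity and finite depth]\label{thm general}
There are $g_0,d_0,\delta_0,C>0$ such that, for $0\le g\le g_0$ and $d_0\le d\le\infty$, there is a smooth family of real-analytic immersed profiles $Z^{A,g,d}$, $0\le A\le\frac12$, with
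\begin{equation}\label{close}
\|Z^{A,g,d}-Z^A\|_{C^k(\R)}\le C_k\,(g+e^{-2d})\qquad\text{for all }k\ge0 .
\end{equation}
The profile is flat at $A=0$ and intersects itself at $A=\frac12$. Whenever it is embedded, the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{part wave} It is the surface of a traveling wave solution of \eqref{euler} with momentum $P_A$.
\item\label{part min} Up to translation, this wave is the unique minimizer of $E$ among configurations with $P=P_A$.
\item\label{part stable} Every classical solution whose distance from this wave satisfies $\dist(0)\le\delta_0$ obeys \eqref{stability}.
\end{enumerate}
\end{theorem}

By \eqref{close}, for each $A_1<A_*$ the profiles with $A\le A_1$ are all embedded once $g$ and $1/d$ are small enough. The theorem therefore includes overhanging waves with $g>0$ and $d<\infty$. The new assertions are \ref{part min} and \ref{part stable}. Existence near a fixed Crapper wave is known from \cite{aaw,deboeck,ceg}, and we rederive it because we need uniformity in $A$. The values of $g_0$ and $d_0$ are not computed.

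Finally, we settle the linear question in favor of Tiron and Choi.

\begin{corollary}[No superharmonic instability]\label{cor spectral}
Let $d=\infty$, and consider any nontrivial wave from Theorem~\ref{thm general}, for instance a Crapper wave with $0<A<A_*$. In the frame of the wave, the linearization of \eqref{euler} has no nonzero smooth $2\pi$-periodic solution proportional to $e^{\lambda t}$ with $\re\lambda\ne0$.
\end{corollary}

\subsection{Idea of the proof}

We use the energy-momentum method of Benjamin \cite{benjamin} and Grillakis, Shatah, and Strauss \cite{gss}. For water waves its decisive step is due to Mielke \cite{mielke}, and was developed by Varholm, Wahl\'en, and Walsh \cite{vww} and by Chen and Walsh \cite{chenwalsh}, whose strategy is our starting point. One minimizes $E-cP$ over the velocity, which leaves an augmented potential depending only on the surface. One then rescales this potential so that it has a nondegenerate limit that can be analyzed by hand. In those works, and in recent ones such as \cite{gui,slease}, the waves are small and solitary, and the conclusion is conditional on a bound in a space smoother than the energy space. The bound is needed because the energy is not differentiable on the energy space of graphs. Direct minimization, as in \cite{buffoni,buffoniburton}, gives conditional stability of a set of minimizers.

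For large waves there is no model equation to compare with. What replaces it here is the choice of unknown $f:=\sqrt{Z_w}$. In deep water, the length of the surface is a Hardy norm of $f$, and the kinetic part of the augmented potential is a Bergman norm of $f^2-1$. The energy is then a polynomial on a Hilbert space, so no conditional bound is required. Moreover, the two norms are related by the inequality
\[
\|uv\|_{\text{Bergman}}\le\|u\|_{\text{Hardy}}\|v\|_{\text{Hardy}},
\]
which goes back to Carleman's proof of the isoperimetric inequality \cite{carleman}; see also \cite{vukotic}. We apply it with $u=(f-1)e^{iw}$ and $v=f+1$. The inequality and its proof by Cauchy--Schwarz are classical. Our observation is that, for this pair, the cases of equality are exactly the Crapper waves, and that the remainder controls the distance to them. A sharp inequality in the Hardy space was put to similar use by G\'erard and Grellier \cite{gerardgrellier} for the cubic Szeg\H{o} equation.

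Gravity and the bed enter as smooth perturbations in the same variables. Rescaling by the amplitude makes the perturbation argument uniform down to the flat state.

\subsection{Plan of the article}

Section~\ref{sec formulation} expresses the energy and momentum as smooth functionals of two square-summable sequences. Section~\ref{sec potential} analyzes the augmented potential, first exactly and then perturbatively, and ends with a coercivity estimate for the energy. The results above are deduced in Section~\ref{sec proofs}. Appendix~\ref{appendix} contains a computation of gradients.

\section{Conformal formulation for periodic waves}\label{sec formulation}

Throughout, $\ell^2$ is the space of complex sequences indexed by $k\ge1$. We regard it as a real Hilbert space, with inner product $\langle a,a'\rangle:=\re\sum a_k\overline{a_k'}$ and norm $\|\cdot\|$. We set
\[
\tau:=e^{-2d},\qquad\mu:=(g,\tau),
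\]
so that Crapper's problem is $\mu=0$. Constants implicit in $\lesssim$ are independent of $A$ and $\mu$.

\subsection{Surface variables}\label{sec conformal}

Given a configuration, there are a unique $h\in(0,\infty]$, infinite exactly when $d$ is, and a unique conformal map $Z$ of $\{-h<\im w<0\}$ onto the periodic extension of $\Omega$ that takes $\R$ to $\Gamma$ and satisfies
\[
Z(w+2\pi)=Z(w)+2\pi,\qquad\int_0^{2\pi}(\re Z(\alpha)-\alpha)\dd\alpha=0 .
\]
By the Kellogg--Warschawski theorem \cite[Chapter 3]{pommerenke}, $Z_w$ extends continuously to the boundary and has no zeros there. Let $\zeta:=e^{-iw}$ and $\eps:=e^{-2h}$. If $d<\infty$, then $Z_w>0$ on the circle $|\zeta|^2=\eps$. If $d=\infty$, then $Z-w$ is holomorphic in the unit $\zeta$-disk. In either case $Z_w$ has a holomorphic square root
\begin{equation}\label{def f}
f=a_0+\sum_{k\ge1}\big(a_k\zeta^k+\eps^k\overline{a_k}\,\zeta^{-k}\big),\qquad a_0>0 .
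\end{equation}
The constant term of $f^2=Z_w$ is $1$, so
\begin{equation}\label{def b}
a_0=\Big(1-2\sum_{k\ge1}\eps^k|a_k|^2\Big)^{1/2},\qquad
f^2=1+\sum_{k\ge1}\big(b_k\zeta^k+\eps^k\overline{b_k}\,\zeta^{-k}\big).
\end{equation}
Let $\Phi$ be the holomorphic function with real part $\phi\circ Z$. Since $\phi$ is single valued and satisfies \eqref{laplace} with finite energy,
\[
\Phi_w=\sum_{k\ge1}\big(v_k\zeta^k+\eps^k\overline{v_k}\,\zeta^{-k}\big).
\]
We define
\begin{equation}\label{def B}
p_k:=\Big(\frac{1-\eps^{2k}}k\Big)^{1/2}v_k,\qquad B_k:=\Big(\frac{1-\eps^{2k}}k\Big)^{1/2}b_k,\qquad N:=\|B\|^2,
\end{equation}
and let $Y(\alpha)$ be the primitive of $\im f^2(\alpha)$ with mean zero. Our unknown is
\[
U:=(a,p)\in\ell^2\times\ell^2,\qquad a=(a_k)_{k\ge1}.
\]
A horizontal translation by $s$ acts on both components through the unitary map $(T(s)a)_k:=e^{iks}a_k$. For sequences, or pairs of them, we write
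\[
\rho(a,a'):=\min_s\|a-T(s)a'\| .
\]
This function is symmetric and satisfies the triangle inequality.

\begin{lemma}[Energy and momentum]\label{lem EP}
For every configuration,
\begin{equation}\label{geometry}
|\Gamma|-2\pi=2\pi\sum_{k\ge1}(1-\eps^k)^2|a_k|^2,\qquad \im Z(\alpha)=Y(\alpha)-\tfrac12N,\qquad\eps=\tau e^{N}.
\end{equation}
Moreover,
\begin{equation}\label{EP formula}
E=\tfrac12\|p\|^2+V,\qquad P=\langle p,B\rangle,
\end{equation}
where
\begin{equation}\label{def V}
V:=2\sum_{k\ge1}(1-\eps^k)^2|a_k|^2+\frac g{2\pi}\int_0^{2\pi}\big(Y-\tfrac12N\big)^2\re f^2\dd\alpha .
\end{equation}
\end{lemma}

\begin{proof}
The length is $\int|f|^2\dd\alpha$, so the first formula follows from Parseval's identity and \eqref{def b}. On the real axis,
\[
Y=\sum_{k\ge1}\frac{1-\eps^k}k\re(b_k\zeta^k),\qquad\re f^2=1+\sum_{k\ge1}(1+\eps^k)\re(b_k\zeta^k),
\]
and hence $\int Y\re f^2\dd\alpha=\pi N$. The condition $\int_\Gamma y\dd x=0$ now gives the second formula. The mean of $\im(Z-w)$ along a horizontal line does not depend on the line. Comparing the surface with the bed gives $h-d=-N/2$ when $d<\infty$, which is the third formula.

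Finally, changing variables,
\[
\int_\Omega|\nabla\phi|^2=\iint|\Phi_w|^2,\qquad\int_\Omega\partial_x\phi=\re\iint\Phi_w\overline{Z_w},
\]
with the integrals on the right taken over one period of the strip. Because $\iint(|\zeta|^{2k}+\eps^{2k}|\zeta|^{-2k})=\pi(1-\eps^{2k})/k$, these equal $\pi\|p\|^2$ and $\pi\langle p,B\rangle$.
\end{proof}

\subsection{Functional analytic setting}

When $\mu=0$ we have $\eps=0$, and the formulas above define $B=B_0(a)$ and $V=V_0(a)=2\|a\|^2$ for every $a\in\ell^2$. For $\mu\ne0$ we work in the ball
\[
\nbhd:=\{a\in\ell^2:\|a\|<4\}.
\]
If $a\in\nbhd$ and $|\eps|\le\frac1{100}$, then \eqref{def f}--\eqref{def B} and \eqref{def V} define $f$ on the real axis, along with $B$, $N$, and $V$, whether or not $a$ comes from a configuration. We allow $g$, $\tau$, and $\eps$ to have either sign here. The number $\mu_0>0$ below will be decreased finitely many times.

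\begin{lemma}[Smoothness]\label{lem smooth}
There is $\mu_0>0$ such that, for $a\in\nbhd$ and $|\mu|<\mu_0$, the equation $\eps=\tau e^{N(a,\eps)}$ has exactly one solution $\eps=\eps(a,\tau)$ with $|\eps|\le\frac1{100}$. The resulting maps from $(a,\mu)$ to $\eps\in\R$, $f\in L^2$, $B_\mu(a)\in\ell^2$, and $V_\mu(a)\in\R$ are smooth, with bounded derivatives of every order. They satisfy $B_\mu\circ T(s)=T(s)B_\mu$, $V_\mu\circ T(s)=V_\mu$, and
\begin{equation}\label{perturb}
\|B_\mu(a)-B_0(a)\|\lesssim|\mu|\|a\|,\qquad\big|V_\mu(a)-2\|a\|^2\big|\lesssim|\mu|\|a\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
First treat $\eps$ as independent. Write $f=f_++f_-$ with $f_+:=\sum_{k\ge1}a_k\zeta^k$. Then $f_+\in L^2$ is linear in $a$, and $f_-\in L^\infty$ is a smooth function of $(a,\eps)$ with bounded derivatives. Thus $2f_+f_-+f_-^2$ depends in the same way on $(a,\eps)$ as an element of $L^2$. To handle $f_+^2$, note that by Cauchy--Schwarz,
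\[
\sum_{k\ge2}\frac1k\Big|\sum_{j=1}^{k-1}a_ja'_{k-j}\Big|^2\le\|a\|^2\|a'\|^2 .
\]
Hence $B\in\ell^2$ is smooth with bounded derivatives. So are $f^2\in L^1$ and $Y\in L^\infty$, and therefore so is $V$.

For small $\tau$, the map $\eps\mapsto\tau e^{N(a,\eps)}$ takes $[-\frac1{100},\frac1{100}]$ into itself and has Lipschitz constant at most $\frac12$. This gives $\eps(a,\tau)$ and its smoothness. The behavior under $T(s)$ is clear from the definitions. Lastly, $B_\mu(0)=0$, $V_\mu(0)=0$, and $\D V_\mu(0)=0$ for all $\mu$, so Taylor's formula gives \eqref{perturb}.
\end{proof}

From now on $E$ and $P$ also denote the functionals \eqref{EP formula} on $\nbhd\times\ell^2$. For $\mu_0$ small, \eqref{perturb} yields
\begin{equation}\label{E norm}
V_\mu(a)\ge\|a\|^2,\qquad\tfrac12\|U\|^2\le E(U)\le3\|U\|^2 .
\end{equation}
The next lemma shows that this setting captures every configuration that we need.

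\begin{lemma}[Configurations of bounded energy]\label{lem localize}
Let $g,\tau\ge0$ and $|\mu|<\mu_0$. If a configuration has $\|a\|<4$ or has energy at most $9$, then $a\in\nbhd$ and $\eps=\eps(a,\tau)$. In particular, it is determined by $U$, and its energy and momentum are $E(U)$ and $P(U)$. Among such configurations with $\|p\|$ bounded, the distance \eqref{distance} is comparable to $\rho(U,U^*)$.
\end{lemma}

\begin{proof}
By Green's theorem, $\frac12\int_\Gamma y^2\dd x$ is the integral of $|y|$ over the symmetric difference of $\Omega$ and $\{-d<y<0\}$, and so it is nonnegative. Either hypothesis therefore gives $|\Gamma|\le34\pi$, by \eqref{EP} or \eqref{geometry}. Since $\Gamma$ meets $\{y=0\}$, we have $|y|\le34\pi$ on it. By \eqref{geometry}, $N\le68\pi$, and hence $\eps\le\tau e^{68\pi}\le\frac1{100}$. If the energy is at most $9$, then $2(1-\eps)^2\|a\|^2\le9$, so $a\in\nbhd$. The uniqueness in Lemma~\ref{lem smooth} shows that $\eps=\eps(a,\tau)$.

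The $a_k$ are Fourier coefficients of $f$, while $f$ and $\eps$ are Lipschitz functions of $a$. The Fourier coefficients of $\psi$, multiplied by $\sqrt k$, are a fixed multiple of $\big((1+\eps^k)/(1-\eps^k)\big)^{1/2}p_k$. These facts give the last claim.
\end{proof}

\subsection{Crapper waves}

The square root of the derivative of \eqref{crapper} is $(1+A\zeta)/(1-A\zeta)$. The Crapper wave therefore corresponds to
\[
a^A:=(2A^k)_{k\ge1},\qquad b_k=4kA^k,\qquad p=c_AB_0(a^A).
\]
With $S_A:=\|a^A\|^2=4A^2/(1-A^2)$, summing the series gives
\begin{equation}\label{crapper values}
\|B_0(a^A)\|^2=S_A(S_A+4)=\frac{16A^2}{(1-A^2)^2},\qquad c_A^2=\frac2{S_A+2},\qquad P_A=c_AS_A(S_A+4).
\end{equation}
Likewise $e_A=\frac12c_A^2S_A(S_A+4)+2S_A$. This confirms \eqref{PAeA}.

\section{Analysis of the augmented potential}\label{sec potential}

\subsection{Eliminating the velocity}

For fixed $a$, the minimum of $E-cP$ is attained at $p=cB_\mu(a)$ and equals the augmented potential $V_\mu(a)-\frac12c^2\|B_\mu(a)\|^2$. We will prescribe the momentum instead of the speed, and so we use its Legendre transform in $c$,
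\[
R_{A,\mu}(a):=\frac{P_A^2}{2\|B_\mu(a)\|^2}+V_\mu(a),\qquad A>0,
\]
with the value $+\infty$ when $B_\mu(a)=0$. If $P(a,p)=P_A$, then $B_\mu(a)\neq0$, and completing the square gives
\begin{equation}\label{square}
E(a,p)=R_{A,\mu}(a)+\frac12\Big\|p-P_A\frac{B_\mu(a)}{\|B_\mu(a)\|^2}\Big\|^2 .
\end{equation}

\subsection{The pure capillary case}

\begin{lemma}[Carleman's inequality with remainder]\label{lem carleman}
For $a\in\ell^2$, let $S:=\|a\|^2$, $q:=a_1/2$, and $r_k:=a_{k+1}-qa_k$. Then
\[
\|B_0(a)\|^2+2\|r\|^2\le S(S+4).
\]
\end{lemma}

\begin{proof}
When $\eps=0$, the coefficient $b_k$ is the sum of the $k$ numbers
\[
t_{k,0}:=2a_k,\qquad t_{k,j}:=a_ja_{k-j}\quad(1\le j\le k-1).
\]
The sum of $|t_{k,j}|^2$ over all $k$ and $j$ is $4S+S^2$. For each $k$,
\[
\sum_{j=0}^{k-1}|t_{k,j}|^2-\frac{|b_k|^2}k=\sum_{j=0}^{k-1}\Big|t_{k,j}-\frac{b_k}k\Big|^2 .
\]
The right side vanishes for $k=1$. For $k\ge2$ it is at least $\frac12|t_{k,0}-t_{k,1}|^2=2|r_{k-1}|^2$. Now sum over $k$.
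\end{proof}

\begin{theorem}[Exact lower bound]\label{thm exact}
Let $0<A<1$ and $a\in\ell^2\setminus\{0\}$. In the notation of Lemma~\ref{lem carleman},
\begin{equation}\label{exact}
R_{A,0}(a)-e_A\ge\frac{P_A^2\|r\|^2}{S^2(S+4)^2}+2\big(\sqrt S-\sqrt{S_A}\big)^2 .
\end{equation}
We have $R_{A,0}(a)=e_A$ if and only if $a=T(s)a^A$ for some $s$. If $A\le\frac12$, then
\begin{equation}\label{coercive0}
R_{A,0}(a)-e_A\gtrsim\rho(a,a^A)^2 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\nu:=S(S+4)$, $N:=\|B_0(a)\|^2$, and $F(S):=P_A^2/(2\nu)+2S$. By \eqref{crapper values}, $F(S_A)=e_A$ and $P_A^2=2S_A^2(S_A+4)^2/(S_A+2)$. Putting the terms over a common denominator,
\[
F(S)-F(S_A)=(S-S_A)^2\Big(\frac2S+\frac{S_A^2}{(S_A+2)S(S+4)}\Big)\ge2\big(\sqrt S-\sqrt{S_A}\big)^2 .
\]
On the other hand, Lemma~\ref{lem carleman} gives
\[
R_{A,0}(a)-F(S)=\frac{P_A^2(\nu-N)}{2N\nu}\ge\frac{P_A^2\|r\|^2}{\nu^2}.
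\]
Adding these proves \eqref{exact}. If its left side vanishes, then $r=0$ and $S=S_A$. Thus $a_k=2q^k$ with $|q|=A$, which says that $a$ is a translate of $a^A$. The converse follows from \eqref{crapper values}.

Now let $A\le\frac12$, so that $S_A\le\frac43$ and $c_A^2\ge\frac35$, and put $\Delta:=R_{A,0}(a)-e_A$. By \eqref{exact}, $|\sqrt S-\sqrt{S_A}|\le\sqrt{\Delta/2}$. If $\Delta\ge S_A/8$, then
\[
\rho(a,a^A)\le\sqrt S+\sqrt{S_A}\le\sqrt{\Delta/2}+2\sqrt{S_A}\lesssim\sqrt\Delta .
\]
Suppose instead that $\Delta<S_A/8$. Then $\sqrt S\le\frac54\sqrt{S_A}$, which implies
\[
|q|\le\tfrac12\sqrt S\le\tfrac34,\qquad\nu\le2S_A(S_A+4)=2P_A/c_A .
\]
Hence \eqref{exact} gives $\|r\|^2\lesssim\Delta$. The sequence $z_k:=a_k-2q^k$ belongs to $\ell^2$ and satisfies $z_1=0$ and $z_{k+1}=qz_k+r_k$. Therefore $\|z\|\le\frac34\|z\|+\|r\|$. Since $(2q^k)$ is a translate of $a^{|q|}$, we obtain
\[
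\rho(a,a^{|q|})\le\|z\|\le4\|r\|\lesssim\sqrt\Delta .
\]
The function $t\mapsto\|a^t\|=2t/\sqrt{1-t^2}$ has derivative at least $2$, so
\[
2\big||q|-A\big|\le\|z\|+\big|\sqrt S-\sqrt{S_A}\big|\lesssim\sqrt\Delta .
\]
As $t\mapsto a^t\in\ell^2$ is Lipschitz on $[0,\frac34]$, this proves \eqref{coercive0}.
\end{proof}

\subsection{Rescaled potential}

The functional $R_{A,\mu}$ is singular at $a=0$, and its minimizers approach that point as $A\to0$. We remove the singularity by setting
\[
J(\xi;A,\mu):=A^{-2}R_{A,\mu}(A\xi),\qquad\xi^A:=(2A^{k-1})_{k\ge1}.
\]
Explicitly, $J=(P_A/A^2)^2/(2\|\widetilde B\|^2)+\widetilde V$, where
\[
\widetilde B:=\int_0^1\D B_\mu(tA\xi)\xi\dd t,\qquad\widetilde V:=\int_0^1(1-t)\D^2V_\mu(tA\xi)[\xi,\xi]\dd t .
\]
These expressions are smooth across $A=0$, and $\|\widetilde B\|=4/(1-A^2)\ge4$ at $(\xi^A;A,0)$. It follows that $J$ is smooth, with bounded derivatives and with $\|\widetilde B\|\ge1$, when $A\in[0,\frac12]$ and $\|\xi-\xi^A\|+|\mu|$ is smaller than an absolute constant.

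To factor out translations, we use the subspace $\Sigma:=\{\xi\in\ell^2:\im\xi_1=0\}$. Every sequence has a translate whose first entry is real and nonnegative. For $A\in[0,\frac12]$,
\begin{equation}\label{slice}
\|\xi-\xi^A\|\lesssim\rho(\xi,\xi^A)\qquad\text{whenever }\xi_1\ge0 .
\end{equation}
Indeed, let $s\in[-\pi,\pi]$ attain $\rho(\xi,\xi^A)$. Then $|s|\lesssim|\xi_1-2e^{is}|\le\rho(\xi,\xi^A)$, and $\|T(s)\xi^A-\xi^A\|\lesssim|s|$.

\begin{lemma}[Second variation]\label{lem hessian}
We have $\D_\xi J(\xi^A;A,0)=0$ for $A\in[0,\frac12]$. There are $\gamma,\delta_1>0$ such that
\[
\D_\xi^2J(\xi;A,\mu)[\dot\xi,\dot\xi]\ge\gamma\|\dot\xi\|^2\qquad\text{for all }\dot\xi\in\Sigma
\]
whenever $A\in[0,\frac12]$, $\|\xi-\xi^A\|\le\delta_1$, and $|\mu|<\mu_0$.
\end{lemma}

\begin{proof}
For $A>0$, Theorem~\ref{thm exact} shows that $\xi^A$ minimizes $J(\cdot\,;A,0)$. By \eqref{coercive0} and \eqref{slice},
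\[
J(\xi;A,0)-J(\xi^A;A,0)\gtrsim\|\xi-\xi^A\|^2\qquad\text{for }\xi\in\Sigma\text{ near }\xi^A .
\]
This gives both claims at $(\xi^A;A,0)$, with a constant independent of $A$. They extend to $A=0$ by continuity. Since the third derivatives of $J$ are bounded, the lower bound persists on a neighborhood of fixed size after halving the constant.
\end{proof}

We construct critical points for $\mu\ne0$ in a space of rapidly decaying real sequences, so that their regularity is automatic. Let
\[
\Y:=\Big\{\xi:\ \xi_k\in\R,\ \ \|\xi\|_\Y:=\sum_{k\ge1}(\tfrac32)^k|\xi_k|<\infty\Big\}\subset\Sigma .
\]

\begin{lemma}[Continuation]\label{lem continuation}
There is a smooth map $(A,\mu)\mapsto\xi^{A,\mu}\in\Y$, defined for $A\in[0,\frac12]$ and $|\mu|\le\mu_0$, such that $\xi^{A,\mu}$ is a critical point of $J(\cdot\,;A,\mu)$ in $\ell^2$ and $\|\xi^{A,\mu}-\xi^A\|_\Y\lesssim|\mu|$.
\end{lemma}

\begin{proof}
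Write $N_\mu:=\|B_\mu\|^2$, and let $\nabla$ denote the $\ell^2$ gradient. Then
\[
\nabla J=\frac{\nabla V_\mu(A\xi)}A-\frac{(P_A/A^2)^2}{2\|\widetilde B\|^4}\,\frac{\nabla N_\mu(A\xi)}A .
\]
Both $\nabla V_\mu$ and $\nabla N_\mu$ vanish at the origin. By Lemma~\ref{lem gradients}, $\nabla J$ is therefore a smooth $\Y$-valued function of $(\xi,A,\mu)$ near the compact curve $\{(\xi^A,A,0):0\le A\le\frac12\}$ in $\Y\times\R\times\R^2$. It vanishes on that curve. Since $\nabla V_0(a)=4a$, the same lemma shows that its derivative in $\xi$ along the curve is $4\,\mathrm{Id}$ plus a compact operator on $\Y$. This derivative is injective by Lemma~\ref{lem hessian}, and hence invertible. The implicit function theorem and the compactness of the curve complete the proof.
\end{proof}

We can now define the waves of Theorem~\ref{thm general}. Set
\begin{equation}\label{def wave}
a^{A,\mu}:=A\xi^{A,\mu},\qquad c_{A,\mu}:=\frac{P_A/A^2}{\|\widetilde B(\xi^{A,\mu};A,\mu)\|^2},\qquad U^{A,\mu}:=\big(a^{A,\mu},\,c_{A,\mu}B_\mu(a^{A,\mu})\big).
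\end{equation}
These are smooth in $(A,\mu)$, and they reduce to the Crapper wave when $\mu=0$. By construction,
\begin{equation}\label{wave facts}
P(U^{A,\mu})=P_A,\qquad\|U^{A,\mu}\|\lesssim A,\qquad|E(U^{A,\mu})-e_A|\lesssim|\mu|A^2 .
\end{equation}
Since $e_A\le e_{1/2}=4.8$, we may assume that $E(U^{A,\mu})\le5$. Moreover,
\begin{equation}\label{critical}
\D E(U^{A,\mu})=c_{A,\mu}\D P(U^{A,\mu}).
\end{equation}
The $p$-component of \eqref{critical} is the definition of $U^{A,\mu}$. For $A>0$ its $a$-component reads $\D V_\mu=\frac12c_{A,\mu}^2\D N_\mu$, which is the equation $\D R_{A,\mu}=0$.

\subsection{Coercivity of the energy}

\begin{theorem}[Coercivity]\label{thm coercive}
If $0<A\le\frac12$ and $|\mu|<\mu_0$, then
\[
E(U)-E(U^{A,\mu})\gtrsim\rho(U,U^{A,\mu})^2\qquad\text{for all }U\in\nbhd\times\ell^2\text{ with }P(U)=P_A .
\]
\end{theorem}

\begin{proof}
Abbreviate $U^*=(a^*,p^*):=U^{A,\mu}$, $R:=R_{A,\mu}$, and $B:=B_\mu$. Note that $R(a^*)=E(U^*)\lesssim A^2$. We first show that
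\begin{equation}\label{coercive R}
R(a)-R(a^*)\gtrsim\rho(a,a^*)^2\qquad\text{for all }a\in\nbhd .
\end{equation}
By \eqref{slice}, there is an absolute $\delta_2>0$ such that, if $\rho(a,a^A)\le\delta_2A$, then some translate of $a/A$ lies in $\Sigma$ within distance $\delta_1$ of $\xi^A$. The critical point $\xi^{A,\mu}$ lies in the same convex set. In this case \eqref{coercive R} follows from Lemma~\ref{lem hessian} and Taylor's formula. If $R(a)\ge2R(a^*)$, then by \eqref{E norm},
\[
R(a)-R(a^*)\ge\tfrac13\big(R(a)+R(a^*)\big)\ge\tfrac13\big(\|a\|^2+\|a^*\|^2\big)\ge\tfrac16\rho(a,a^*)^2 .
\]
It remains to treat the case where $\rho(a,a^A)>\delta_2A$ and $R(a)<2R(a^*)$. Then $\|a\|\lesssim A$, and $\|B(a)\|\gtrsim A$ because $P_A\ge16A^2$. So \eqref{perturb} gives $|R(a)-R_{A,0}(a)|\lesssim|\mu|A^2$. Combining this with \eqref{coercive0} and \eqref{wave facts}, we find absolute constants $\gamma_0,C_0>0$ for which
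\[
R(a)-R(a^*)\ge\gamma_0\rho(a,a^A)^2-C_0|\mu|A^2\ge\tfrac12\gamma_0\rho(a,a^A)^2,
\]
provided that $\mu_0$ is small. Since $\|a^*-a^A\|\lesssim|\mu|A$, we may also assume that $\rho(a,a^*)\le2\rho(a,a^A)$. This proves \eqref{coercive R}.

Now let $\Delta:=E(U)-E(U^*)$, which is nonnegative by \eqref{square} and \eqref{coercive R}. If $\Delta\ge A^2$, then \eqref{E norm} gives $\rho(U,U^*)^2\lesssim E(U)+E(U^*)\lesssim\Delta$. Suppose that $\Delta<A^2$. After translating $U$, we have by \eqref{square} and \eqref{coercive R} that
\[
\|a-a^*\|^2+\Big\|p-P_A\frac{B(a)}{\|B(a)\|^2}\Big\|^2\lesssim\Delta .
\]
Furthermore, $P_A/\|B(a)\|\le\sqrt{2E(U)}\lesssim A$ and $\|B(a^*)\|\ge A$. The distance formula for inversion in the unit sphere then yields
\[
\Big\|P_A\frac{B(a)}{\|B(a)\|^2}-p^*\Big\|=\frac{P_A\|B(a)-B(a^*)\|}{\|B(a)\|\,\|B(a^*)\|}\lesssim\|a-a^*\| .
\]
Hence $\|U-U^*\|^2\lesssim\Delta$.
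\end{proof}

\section{Proof of the main results}\label{sec proofs}

In this section $g,\tau\ge0$, and $g_0,d_0$ are chosen so that $|\mu|<\mu_0$.

\subsection{Minimizers and traveling waves}

\begin{proof}[Proof of Theorem~\ref{thm min}]
Changing the sign of $\phi$ if necessary, we may assume that $P\ge0$. If $P=0$, the claim follows from $E=\frac12\|p\|^2+2\|a\|^2$. Otherwise it follows from \eqref{square} and Theorem~\ref{thm exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm general}, apart from \ref{part stable}]
Let $f$ be given by \eqref{def f} with $a=a^{A,\mu}$ and $\eps=\eps(a,\tau)$, and let $h=d-N/2$. Define $Z=Z^{A,g,d}$ as the primitive of $f^2$ for which $Z(\alpha)-\alpha$ has mean $-iN/2$. The computations in Lemma~\ref{lem EP} show that $\int y\dd x=0$ along the profile, and that $\im Z=-d$ on $\{\im w=-h\}$ if $d<\infty$.

We have $\|a-a^A\|_\Y+\eps\lesssim|\mu|$. It follows that $Z$ is real analytic on $\R$ and satisfies \eqref{close}. It also follows that on the closed annulus $\sqrt\eps\le|\zeta|\le1$, the function $f$ differs by $O(|\mu|^{1/2})$ from $(1+A\zeta)/(1-A\zeta)$, whose modulus is at least $\frac13$. So $f$ has no zeros, and the profile is immersed.

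Write $Z(\alpha)=x(\alpha)+iy(\alpha)$. Since $a$ is real, $x$ is odd and $y$ is even. For the Crapper wave,
\[
x(\alpha)=\alpha+\frac{4A\sin\alpha}{1-2A\cos\alpha+A^2},
\]
and so $x(\pi-2)>\pi+\frac1{10}$ when $0.49\le A\le\frac12$. By \eqref{close}, the perturbed profile has $x(\pi-2)>\pi$ for these $A$. Then $x(\alpha)=\pi$ for some $\alpha\in(0,\pi)$, and $Z(\alpha)=Z(2\pi-\alpha)$. Thus
\begin{equation}\label{embedded}
\text{the profile can be embedded only if }A<0.49 .
\end{equation}

Assume now that it is embedded. The case $A=0$ is the state of rest, for which \ref{part wave} and \ref{part min} are immediate, so let $A>0$ and $c:=c_{A,\mu}$. For large $d_0$ the profile lies above the bed, and $Z$ is univalent by the argument principle. Taking $\Phi=c(Z-w)$, we obtain a configuration $(\Gamma,\phi)$ with coordinates $U^{A,\mu}$. Any other configuration with momentum $P_A$ either has energy larger than $9$, or is covered by Lemma~\ref{lem localize} and Theorem~\ref{thm coercive}. This proves \ref{part min}.

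For \ref{part wave}, observe that $\phi-cx=-c\re Z^{-1}$ has zero normal derivative on $\Gamma$. This is the kinematic condition for a wave of speed $c$. Since $|\nabla(\phi-cx)|=c/|Z_\alpha|$ on $\Gamma$, the dynamic condition is
\begin{equation}\label{bernoulli}
\frac{c^2}{2|Z_\alpha|^2}+gy-\kappa=\text{const}.
\end{equation}
Every smooth surface near $\Gamma$ with the same mean level carries a potential for which $P=P_A$ and the last term of \eqref{square} vanishes. So by \ref{part min}, $\Gamma$ minimizes
\begin{equation}\label{shape}
|\Gamma|+\frac g2\int_\Gamma y^2\dd x+\frac{\pi P_A^2}{2N}
\end{equation}
among such surfaces. Deform $\Gamma$ through them with normal velocity $\mathfrak v$, which may be any smooth function with $\int_\Gamma\mathfrak v\dd s=0$. The first two terms of \eqref{shape} vary by $\int_\Gamma(gy-\kappa)\mathfrak v\dd s$.

For the third we use Hadamard's variational formula \cite[Chapter 5]{henrotpierre}. The harmonic function $\beta:=\im Z^{-1}$ vanishes on $\Gamma$ and has flux $2\pi$ across it. By \eqref{geometry}, $\beta-y=N/2$ on the bed, or in the limit $y\to-\infty$. Its variation $\dot\beta$ is bounded and harmonic with zero flux, and it equals $-\mathfrak v/|Z_\alpha|$ on $\Gamma$ and $\dot N/2$ at the bottom. The mean of $\dot\beta\circ Z$ is the same on all horizontal lines, and so
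\[
\dot N=-\frac1\pi\int_\Gamma\frac{\mathfrak v}{|Z_\alpha|^2}\dd s .
\]
Because $c=P_A/N$, the variation of \eqref{shape} is the integral of $\mathfrak v$ against the left side of \eqref{bernoulli}. It vanishes for all $\mathfrak v$ of mean zero, which proves \eqref{bernoulli}.
\end{proof}

\subsection{Nonlinear stability}

\begin{proof}[Proof of Theorem~\ref{thm general}\ref{part stable} and Theorem~\ref{thm crapper}]
Let $U^*:=U^{A,\mu}$, where $A<0.49$ by \eqref{embedded}, and let $U(t)$ be the coordinates of the solution. If $\delta_0$ is small, then $a(0)\in\nbhd$. By Lemma~\ref{lem localize},
\[
\delta:=\rho(U(0),U^*)\lesssim\dist(0).
\]
Since $E(U^*)\le5$, we may assume that the initial energy is at most $9$. Lemma~\ref{lem localize} then applies at all times, and it suffices to prove that $\rho(U(t),U^*)\lesssim\delta$. After a translation, $\delta=\|U(0)-U^*\|$. Let $\theta>0$ be a small absolute constant, chosen below.

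If $\delta\ge\theta A$, then $\|U^*\|+\|U(0)\|\lesssim\delta$. By \eqref{E norm},
\[
\|U(t)\|^2\le2E(U(t))\le2E(U(0))\lesssim\delta^2,
\]
which gives the claim.

If $\delta<\theta A$, then \eqref{EP formula} and \eqref{wave facts} give $|P(U(0))-P_A|\lesssim A\delta$. We also have $\mathrm dP_A/\mathrm dA\ge32A$. Hence, for $\theta$ small, there is $A'\in[A/2,1.02A]\subset(0,\frac12]$ such that
\[
P(U(0))=P_{A'},\qquad|A'-A|\lesssim\delta .
\]
The state $U':=U^{A',\mu}$ need not have an embedded profile, and we will not use that it does. It satisfies $\|U'-U^*\|\lesssim\delta$, and by \eqref{critical} it is a critical point of $E-c'P$, where $c':=c_{A',\mu}$. Theorem~\ref{thm coercive}, the conservation laws, and Taylor's formula now yield
\[
\rho(U(t),U')^2\lesssim E(U(0))-E(U')=(E-c'P)(U(0))-(E-c'P)(U')\lesssim\delta^2 .
\]
The triangle inequality finishes the proof.
\end{proof}

\subsection{Spectral stability}

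\begin{proof}[Proof of Corollary~\ref{cor spectral}]
In conformal variables \cite{dyachenko}, the conditions \eqref{boundary} on the real axis become
\[
\im\frac{Z_t}{Z_\alpha}=-\frac{\im\Phi_\alpha}{|Z_\alpha|^2},\qquad
\re\Big(\Phi_t-\frac{\Phi_\alpha Z_t}{Z_\alpha}\Big)+\frac{|\Phi_\alpha|^2}{2|Z_\alpha|^2}+g\im Z=\frac1{|Z_\alpha|}\im\frac{Z_{\alpha\alpha}}{Z_\alpha}+\text{const}.
\]
The functions $Z_t/Z_w$ and $\Phi_t$ are holomorphic, so these equations and the normalization of $Z$ determine $\partial_tU$. In the frame of the wave $U^*$ with speed $c$, we obtain a system $\partial_tU=X(U)$ with $X(U^*)=0$. For large $m$, the map $X$ is smooth from a neighborhood of $U^*$ in $\ell^2\times\ell^2$ weighted by $k^{m+2}$ into the same space weighted by $k^m$. The conservation laws say that $\D E(U)X(U)=\D P(U)X(U)=0$. Set
\[
L:=\D X(U^*),\qquad H:=\D^2(E-cP)(U^*),\qquad\Lambda:=\D P(U^*),\qquad\Theta:=T'(0)U^* .
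\]
Expanding the conservation laws at $U^*$ and using \eqref{critical}, we find that
\begin{equation}\label{linear laws}
\Lambda L\dot U=0,\qquad H[\dot U,L\dot U]=0
\end{equation}
for all smooth $\dot U$. By translation invariance, $\Theta$ lies in the kernels of $L$, $H$, and $\Lambda$.

Suppose that $\Lambda\dot U=0$ and $\dot U\perp\Theta$. Rescaling the $p$-component of $U^*+s\dot U$, we obtain a curve $U_s=U^*+s\dot U+O(s^2)$ on which $P=P_A$. The orbit of $U^*$ is a smooth embedded circle with tangent $\Theta$, so $\rho(U_s,U^*)=|s|\|\dot U\|+o(s)$. Theorem~\ref{thm coercive} then gives $H[\dot U,\dot U]\gtrsim\|\dot U\|^2$. Thus $H$ is nonnegative on $\ker\Lambda$ and vanishes there only on $\R\Theta$.

Let $\dot U_1$ and $\dot U_2$ be the real and imaginary parts of an eigenvector of the complexification of $L$, with eigenvalue $\lambda$ and $\re\lambda\ne0$. By \eqref{linear laws}, both lie in $\ker\Lambda$, and
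\[
(\re\lambda)\big(H[\dot U_1,\dot U_1]+H[\dot U_2,\dot U_2]\big)=H[\dot U_1,L\dot U_1]+H[\dot U_2,L\dot U_2]=0 .
\]
So both are multiples of $\Theta$. This forces $\lambda=0$, a contradiction.
\end{proof}

\appendix

\section{Elementary gradient formulas}\label{appendix}

\begin{lemma}[Gradients]\label{lem gradients}
The $\ell^2$ gradients $\nabla N_\mu(a)$ and $\nabla V_\mu(a)$ are smooth $\Y$-valued functions of $a\in\Y\cap\nbhd$ and $|\mu|<\mu_0$. The derivative of $\nabla N_0$ at any point is a compact operator on $\Y$.
\end{lemma}

\begin{proof}
Let $\W$ be the Banach algebra of functions $u=\sum_{k\in\Z}u_ke^{-ik\alpha}$ with $\sum(\frac32)^{|k|}|u_k|<\infty$. Complex conjugation and bounded Fourier multipliers act boundedly on it. One such multiplier is $\partial^{-1}$, which removes the mean and takes the primitive of mean zero. Put $(u,v):=\frac1{2\pi}\re\int u\bar v\dd\alpha$.

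At first, regard $a$, $a_0$, $\eps$, and a real number $n$ as independent variables. Then $f$ and $Y=\partial^{-1}\im f^2$ are smooth $\W$-valued functions of them. Let $G:=\frac1{2\pi}\int(Y-n)^2\re f^2\dd\alpha$. A variation $\dot f$ of $f$ produces
\begin{align*}
\dot N&=\Big(4\bar f\sum_{k\ge1}\frac{1-\eps^{2k}}kb_ke^{-ik\alpha},\ \dot f\Big),\\
\dot G&=\Big(2\bar f\big[(Y-n)^2-2i\,\partial^{-1}\big((Y-n)\re f^2\big)\big],\ \dot f\Big).
\end{align*}
Each has the form $(u,\dot f)$ with $u$ a smooth $\W$-valued function. By \eqref{def f}, the corresponding gradient in $a$ is $(u_k+\eps^k\overline{u_{-k}})_{k\ge1}$, which is smooth with values in the complexification of $\Y$. The same holds for the gradient $(4(1-\eps^k)^2a_k)_{k\ge1}$ of the first term of \eqref{def V}.

Now substitute $a_0$ from \eqref{def b}, then $n=N/2$, and then $\eps=\eps(a,\tau)$. By the chain rule, this only adds smooth scalar multiples of
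\[
\nabla_aa_0=-\frac2{a_0}(\eps^ka_k)_{k\ge1},\qquad\nabla_aN,\qquad\nabla\eps=\frac{\eps\,\nabla_aN}{1-\eps\,\partial_\eps N}.
\]
The last denominator is at least $\frac12$ by the proof of Lemma~\ref{lem smooth}. Replacing $a$ by $\bar a$ replaces $f(\alpha)$ by $\overline{f(-\alpha)}$ and leaves $N_\mu$ and $V_\mu$ unchanged. Their gradients are therefore real at real $a$, which proves the first claim.

When $\mu=0$, the formula for $\dot N$ gives, with $a_0=1$,
\[
(\nabla N_0(a))_j=4\sum_{k\ge j}\frac{b_k\,\overline{a_{k-j}}}k .
\]
Since $j/k\le1$ and $(\frac32)^j\le(\frac32)^k$ in this sum, $\nabla N_0$ is a continuous polynomial map from $\Y$ into $\{\xi:(j\xi_j)\in\Y\}$. The latter space embeds compactly in $\Y$.
\end{proof}

\end{document}
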